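\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HC}{\mathbb{H}^n_{\mathbb{C}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}{\mathrm{span}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\renewcommand{\hat}{\widehat}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

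\begin{document}

\title[Lattice points in complex hyperbolic spaces]{Lattice points in complex hyperbolic spaces and the exponents of the Gauss circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F72. Secondary: 11P21, 22E40, 43A90}
\keywords{Hyperbolic lattice point problem, complex hyperbolic space, mean square of the error term, Picard modular groups}

\begin{abstract}
We study the error term for the number of points of a lattice orbit in a ball of radius $R$ in complex hyperbolic $n$-space. With $X = \cosh R$, the count has order $X^{2n}$, and the classical spectral estimate saves less than one power of $X$. We prove that for every lattice and every pair of centres the saving is at least $3/2 - O(n^{-1/2})$ in mean square over the radius, and that for Picard modular groups it can be no larger than $3/2$. This determines the optimal mean square exponent in the limit of large dimension. For individual radii we obtain the saving $4/3 - O(n^{-1/2})$. The numbers $3/2$ and $4/3$ are those of Hardy--Cram\'er and of Sierpi\'nski in the Gauss circle problem.
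\end{abstract}

\maketitle

\section{Introduction}

The number of integer points in a Euclidean disc of radius $X$ is $\pi X^2 + O(X^{2/3})$ by a theorem of Sierpi\'nski \cite{Sierpinski}, and by work of Hardy \cite{Hardy} and Cram\'er \cite{Cramer} the error has root mean square of exact order $X^{1/2}$. Relative to the main term, one thus saves $4/3$ powers of $X$ at every radius and exactly $3/2$ powers on average. The \emph{hyperbolic lattice point problem} asks for the corresponding savings when $\Z^2$ is replaced by a lattice orbit in a symmetric space of rank one. For the hyperbolic plane the mean square exponent is known, see \cite{PhillipsRudnick, Chamizo, Cherubini}. In higher dimensions the Laplacian has too many eigenvalues for the same methods to be sharp, and for prescribed centres the problem is open both pointwise and in mean square. We refer to \cite{Katsivelos, ChatzakosDimakis} for recent accounts.

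Here we treat complex hyperbolic spaces of large dimension. We show that the best mean square saving valid for all lattices and all centres tends to $3/2$ with the dimension, and that a saving tending to $4/3$ holds at every radius. The upper bounds require neither arithmeticity nor cocompactness. The Euclidean exponents appear because the hyperbolic cosine of the distance is the modulus of a complex number. Counting in a ball is therefore a circle problem for a measure in the plane, and we prove that the Fourier transform of this measure is hardly larger than that of a planar lattice.

\subsection{Counting functions}

For $n \geq 2$, consider the Hermitian form $[x, y] = x_0 \overline{y}_0 - x_1 \overline{y}_1 - \dots - x_n \overline{y}_n$ on $\C^{1 + n}$ and the quadric $\cQ = \{ x : [x, x] = 1 \}$. \emph{Complex hyperbolic space} is the quotient $\HC = \cQ / \mathrm{U}(1)$ with the metric $d$ given by
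\[
c(x, y) := \cosh d(x, y) = |[x, y]| \, .
\]
We write $o = (1, 0, \dots, 0)$ and $B_X = \{ x : c(o, x) \leq X \}$. The Riemannian volume $m$ satisfies $m(B_X) = \frac{\pi^n}{n!} (X^2 - 1)^n$. Given a lattice $\Gamma < \PU(1, n)$ and centres $z, w \in \HC$, the \emph{counting function} is
\[
N(X) = N(X; z, w) = \# \big\{ \gamma \in \Gamma : c(z, \gamma w) \leq X \big\} \, .
\]

Below $n^2$, the spectrum of the Laplacian on $\Gamma \backslash \HC$ consists of finitely many eigenvalues $s_j(2n - s_j)$, where $2n = s_0 > s_1 \geq \dots \geq s_J > n$. Let $u_0, \dots, u_J$ be corresponding real orthonormal eigenfunctions, and let $\omega_s$ be the spherical function with eigenvalue $s(2n - s)$. The \emph{main term} and the \emph{error term} are
\[
M(X) = \sum_{j = 0}^J u_j(z) u_j(w) \int_{B_X} \omega_{s_j} \, dm \, , \qquad E(X) = E(X; z, w) = N(X) - M(X) \, .
\]
The term $j = 0$ is $m(B_X)/\covol(\Gamma)$, and the $j$th integral is asymptotic to a multiple of $X^{s_j}$. Bruggeman, Miatello and Wallach \cite{BMW} extended the estimates of Selberg and of Lax and Phillips \cite{LaxPhillips} to all spaces of rank one. For $\HC$ their theorem reads
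\begin{align}
\label{EqClassical}
E(X) \ll_{\varepsilon} X^{2n - 1 + \frac{1}{2n + 1} + \varepsilon} \, , \quad \forall \, \varepsilon > 0 \, .
\end{align}
The saving in \eqref{EqClassical} is smaller than $1$ in every dimension. We have found no better bound for general lattices and centres in the literature, even in mean square.

\subsection{The error term in mean square}

Our first result is an upper bound of Cram\'er type.

\begin{theorem}
\label{TheoremMeanSquare}
Let $n \geq 100$, let $\Gamma < \PU(1, n)$ be a lattice and let $z, w \in \HC$. Then, as $X \rightarrow +\infty$,
\[
\Big( \frac{1}{X} \int_X^{2X} |E(x)|^2 \, dx \Big)^{1/2} \ll_{\Gamma, z, w} X^{2n - \frac{3}{2} + \frac{8}{\sqrt{n}}} \, .
\]
\end{theorem}

The number $3/2$ cannot be increased. By the \emph{Picard modular group} we mean the image of $\mathrm{U}(1, n; \Z[i])$ in $\PU(1, n)$.

\begin{theorem}
\label{TheoremPicard}
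Let $n \geq 7$ and let $\Gamma$ be the Picard modular group. Then there is a point $w \in \HC$ such that
\[
\limsup_{X \rightarrow +\infty} \, \frac{1}{X^{2n - \frac{3}{2}}} \cdot \frac{1}{X} \int_X^{2X} |E(x; o, w)| \, dx > 0 \, .
\]
\end{theorem}

Let $\theta_n$ denote the supremum of those $\theta$ for which the root mean square of $E$ over $[X, 2X]$ is $O_{\Gamma, z, w}(X^{2n - \theta})$ for every lattice $\Gamma < \PU(1, n)$ and all $z, w$. The two theorems combine to the following statement.

\begin{corollary}
\label{CorollaryExponent}
For $n \geq 100$ we have $\frac{3}{2} - \frac{8}{\sqrt{n}} \leq \theta_n \leq \frac{3}{2}$. In particular, $\theta_n \rightarrow \frac{3}{2}$ as $n \rightarrow +\infty$.
\end{corollary}

The nearest earlier results concern real hyperbolic $n$-space, where the main term has order $X^{n - 1}$. Phillips and Rudnick \cite{PhillipsRudnick} found arithmetic lattices with error $\Omega(X^{n - 2})$, caused by jumps of the counting function. The lower bound in Theorem \ref{TheoremPicard} comes instead from an oscillation as in Hardy's theorem. Chatzakos and Dimakis \cite{ChatzakosDimakis} recently proved square root cancellation in real hyperbolic spaces for almost every pair of centres. Their method does not apply to a prescribed pair, and Theorem \ref{TheoremPicard} shows that in $\HC$ the error at a prescribed pair can be far larger than the square root $X^n$.

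\subsection{The pointwise error term}

Without averaging over the radius we approach Sierpi\'nski's exponent.

\begin{theorem}
\label{TheoremPointwise}
Let $n \geq 100$, let $\Gamma < \PU(1, n)$ be a lattice and let $z, w \in \HC$. Then, as $X \rightarrow +\infty$,
\[
E(X) \ll_{\Gamma, z, w} X^{2n - \frac{4}{3} + \frac{7}{\sqrt{n}}} \, .
\]
\end{theorem}

\begin{remark}
Theorem \ref{TheoremMeanSquare} improves on \eqref{EqClassical} for $n \geq 256$, and Theorem \ref{TheoremPointwise} does so for $n \geq 441$. The constants $8$ and $7$ are not optimized. We do not determine $\theta_n$ for any fixed $n$. For the pointwise saving we leave a gap between $4/3$ and $3/2$ even in the limit. This is to be expected, since the counting problem for the Picard modular group is a weighted Gauss circle problem, see Equation \eqref{EqPicardCount}.
\end{remark}

\subsection{The planar measure of a lattice orbit}

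Fix a smooth function $\chi : \R \rightarrow [0, 1]$ that is supported in $(1/4, 8)$ and equals $1$ on $[1/2, 4]$. For $\rho > 0$ let $\tau_{\rho}$ be the uniform probability measure on the circle $|\zeta| = \rho$ in $\C$. Writing $c_{\gamma} = c(z, \gamma w)$, we attach to the orbit the positive radial measure
\[
\nu_X = \sum_{\gamma \in \Gamma} \chi(c_{\gamma}/X) \, \tau_{c_{\gamma}/X} \, .
\]
Its Fourier transform $\hat{\nu}_X(\xi) = \int \e^{-i \Re(\overline{\xi} \zeta)} d\nu_X(\zeta)$ depends only on $t = |\xi|$, and
\[
\hat{\nu}_X(t) = \sum_{\gamma \in \Gamma} \chi(c_{\gamma}/X) \, J_0(t c_{\gamma}/X) \, ,
\]
where $J_0$ is the Bessel function. Spectral theory controls $\hat{\nu}_X(t)$ for $t$ slightly smaller than $X$. Both upper bounds above rest on the following estimates for the remaining frequencies.

\begin{theorem}
\label{TheoremFourier}
Let $n \geq 100$. For large $X$ and $X^{1 - 3/n} \leq T \leq X^2$,
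\begin{enumerate}
\item $|\hat{\nu}_X(T)| \ll_{\Gamma, z, w} X^{2n - 1 + \frac{9}{2\sqrt{n}}}$,
\item $\displaystyle \int_0^T |\hat{\nu}_X(t)| \, t \, dt \ll_{\Gamma, z, w} T^2 X^{2n - 2 + \frac{21}{2\sqrt{n}}}$.
\end{enumerate}
\end{theorem}

For comparison, spread a mass $X^{2n}$ evenly over the points of $X^{-1}\Z[i]$ in an annulus. The Fourier transform then has peaks of height $X^{2n}$, of which $O(T/X)$ lie on a circle of radius $T \geq X$ and $O((T/X)^2)$ lie inside it. Theorem \ref{TheoremFourier} says that every lattice orbit obeys the resulting bounds, up to a factor $X^{O(1/\sqrt{n})}$.

For the proof we cut the geodesic from $z$ to $\gamma w$ into a long and a short piece. This turns the sum over $\Gamma$ into bilinear sums over two separated sets, a device familiar from the study of thin groups \cite{BourgainKontorovich}. H\"older's inequality and a sampling inequality, in the spirit of the double large sieve \cite{BombieriIwaniec}, reduce these sums to a count of approximate linear relations among the short pieces. In large dimension such relations are so rare that we can use a moment of order comparable to $n$, and only the separation of the orbit is needed to see this. The plan of counting lattice points in large dimension through the $L^1$-norm of a characteristic function is that of Bentkus and G\"otze \cite{BentkusGotze}, whose argument uses the additive structure of $\Z^n$.

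\medskip
\noindent\textbf{Notation}: Implied constants may depend on $n$ and on fixed cutoff functions. In statements about a lattice they may also depend on $\Gamma, z, w$. We abbreviate $\kappa = n^{-1/2}$.

\tableofcontents

\section{Harmonic analysis on complex hyperbolic spaces}
\label{SectionHarmonic}

Subsection \ref{SubsectionSeparated} contains the packing bounds that we need for separated sets. We collect the standard spectral facts in Subsection \ref{SubsectionSpherical} and apply them to smooth counting functions in Subsection \ref{SubsectionSmooth}.

\subsection{Separated sets}
\label{SubsectionSeparated}

Let $\norm{\cdot}$ be the Euclidean norm on $\C^{1 + n}$. If $x \in \cQ$ represents a point of $B_Y$, then $\norm{x}^2 = 2|x_0|^2 - 1 \leq 2Y^2$.

\begin{definition}
Let $a > 0$. A subset of $\HC$ is \emph{$a$-separated} if any two of its points are at distance at least $a$. We identify such a set with an arbitrary set of representatives in $\cQ$.
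\end{definition}

\begin{lemma}
\label{LemmaPacking}
Let $Y \geq 1$ and let $P \subset B_Y$ be $a$-separated. Then
\begin{enumerate}
\item $|P| \ll_a Y^{2n}$.
\item Every Euclidean ball of radius $1$ in $\C^{1 + n}$ contains $O_a(Y)$ elements of $P$.
\item If $V \subset \C^{1 + n}$ is a real subspace of real dimension $j$ and $K \geq 1$, then $O_{a, K}(Y^{j + 1})$ elements of $P$ lie within Euclidean distance $K$ of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because the hyperbolic balls of radius $a/2$ around the points of $P$ are disjoint and contained in $B_{\e^{a} Y}$.

For (2), fix an element $x \in P$ in the ball and write the elements of $P$ in the ball as $x + h$ with $\norm{h} \leq 2$. The equation $[x + h, x + h] = 1$ gives $\Re [x, h] = -[h, h]/2 = O(1)$, while $|\Im [x, h]| \leq 2\sqrt{2} \, Y$. Sort the elements into $O(Y)$ classes according to the integer part of $\Im [x, h]$. If $x + h$ and $x + h'$ belong to the same class, then
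\[
[x + h, x + h'] = 1 + \overline{[x, h]} + [x, h'] + [h, h'] = O(1) \, .
\]
Each class therefore has bounded hyperbolic diameter, and so it has $O_a(1)$ elements.

For (3), the vectors of norm at most $\sqrt{2} \, Y$ within distance $K$ of $V$ can be covered by $O_K(Y^j)$ Euclidean unit balls. Now apply (2).
\end{proof}

\subsection{Spherical functions and the pre-trace formula}
\label{SubsectionSpherical}

In the variable $c = \cosh r$, where $r = d(o, \cdot)$, the radial parts of the volume and of the Laplacian are
\begin{align}
\label{EqRadial}
\frac{2\pi^n}{(n - 1)!} (c^2 - 1)^{n - 1} c \, dc \quad \mbox{ and } \quad \Delta = (c^2 - 1) \partial_c^2 + \big( (2n + 1)c - c^{-1} \big) \partial_c \, .
\end{align}
The spherical function $\omega_s$ is the radial solution of $\Delta \omega_s = -s(2n - s) \omega_s$ with $\omega_s(o) = 1$. It is a Jacobi function of type $(n - 1, 0)$. For $n < s \leq 2n$ it is bounded, and hence so are all its derivatives in $r$, by elliptic regularity. For $\lambda \geq 0$ we have
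\begin{align}
\label{EqSphericalOne}
|\omega_{n + i\lambda}(r)| &\ll (1 + r) \e^{-nr} \, , && r \geq 0 \, , \\
\label{EqSphericalTwo}
|\omega_{n + i\lambda}(r)| &\ll (1 + r) \e^{-nr} (1 + \lambda)^{-n + \frac{1}{2}} \, , && r \geq 1 \, .
\end{align}
The first bound is the majorization by $\omega_n$. The second follows from the first if $\lambda \leq 1$. If $\lambda \geq 1$ it follows from the Harish-Chandra expansion, since the $\mathbf{c}$-function has size $\lambda^{-n + 1/2}$. See \cite{FlenstedJensen, Koornwinder}.

For a smooth radial function $F$ of compact support, put $\widetilde{F}(s) = \int F \omega_s \, dm$. The spectral decomposition of $L^2(\Gamma \backslash \HC)$, for which we refer to \cite{BMW}, gives the \emph{pre-trace formula}
\begin{align}
\label{EqPreTrace}
\sum_{\gamma \in \Gamma} F(d(z, \gamma w)) = \sum_{j = 0}^J \widetilde{F}(s_j) u_j(z) u_j(w) + \int_{[0, \infty)} \widetilde{F}(n + i\lambda) \, d\mu_{z, w}(\lambda) \, .
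\end{align}
Here $\mu_{z, w}$ collects the eigenfunctions with eigenvalue at least $n^2$ and the Eisenstein series. The measures $\mu_{z, z}$ are positive, and $2|\mu_{z, w}| \leq \mu_{z, z} + \mu_{w, w}$. They satisfy the local Weyl bound
\begin{align}
\label{EqWeyl}
|\mu_{z, w}|([0, \Lambda]) \ll \Lambda^{2n} \, , \quad \forall \, \Lambda \geq 1 \, .
\end{align}
Indeed, $\mu_{z, z}([0, \Lambda])$ is at most a constant times the heat kernel of $\Gamma \backslash \HC$ at $(z, z)$ and time $\Lambda^{-2}$, which is $O(\Lambda^{2n})$ by the Gaussian upper bound. The same argument is written out for diffraction measures on real hyperbolic spaces in \cite{BjorklundBylehn}.

\subsection{Smooth counting functions}
\label{SubsectionSmooth}

We set $N = M = 0$ on $[0, 1)$ and regard $dN$, $dM$ and $dE$ as Stieltjes measures.

\begin{lemma}
\label{LemmaSmoothCounting}
Let $X \geq 8$ and $T \geq 1$. Let $f$ be a smooth function on $[0, \infty)$, supported in $[0, 8]$, with $|f^{(j)}| \ll_j T^j$ for all $j \geq 0$. If $T > 1$, assume also that $f$ vanishes on $[0, 1/4]$. Then
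\[
\int f(c/X) \, dE(c) \ll T^{n + \frac{1}{2}} X^n \log X \, .
\]
\end{lemma}

\begin{proof}
Let $F = f(c(o, \cdot)/X)$. The integral in the statement is the last term of \eqref{EqPreTrace}. By \eqref{EqRadial} we have $|\Delta^j F| \ll_j T^{2j}$, and
\[
(n^2 + \lambda^2)^j |\widetilde{F}(n + i\lambda)| \leq \int |\Delta^j F| \, |\omega_{n + i\lambda}| \, dm \, .
\]
If $T > 1$, then $F$ is supported where $r \geq 1$, and \eqref{EqSphericalTwo} yields
\[
\widetilde{F}(n + i\lambda) \ll_j (1 + \lambda)^{-n + \frac{1}{2}} (1 + \lambda/T)^{-2j} X^n \log X \, , \quad \forall \, j \geq 0 \, .
\]
If $T = 1$, the same bound follows from \eqref{EqSphericalOne} by increasing $j$. It remains to sum over dyadic ranges of $\lambda$ using \eqref{EqWeyl}.
\end{proof}

\begin{lemma}
\label{LemmaMainTerm}
Let $g$ be a fixed smooth function supported in $(1/4, 8)$ and let $X \geq 8$. Then the measure $\int g(c/X) \, \tau_{c/X} \, dM(c)$ on $\C$ has a density that is $O(X^{2n})$, and for every $A > 0$,
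\[
\int g(c/X) J_0(tc/X) \, dM(c) \ll_A X^{2n} (1 + t)^{-A} \, , \quad \forall \, t \geq 0 \, .
\]
\end{lemma}

\begin{proof}
By \eqref{EqRadial} and the bounds on the derivatives of $\omega_{s_j}$, the density is $X^{2n}$ times a function on the annulus $1/4 \leq |\zeta| \leq 8$ whose derivatives are bounded independently of $X$. The displayed integral is its Fourier transform.
\end{proof}

\section{Hermitian products of separated sets}
\label{SectionBilinear}

No group appears in this section. In Subsection \ref{SubsectionRelations} we bound the measure of the set of approximate linear relations in a separated set, and in Subsection \ref{SubsectionBilinear} we deduce a bound for bilinear exponential sums.

For $T \geq 1$, let $\sigma_T^{(1)}$ be arc length measure on the circle $|\xi| = T$ in $\C$, and let $\sigma_T^{(2)}$ be Lebesgue measure on the disc $|\xi| \leq T$. Implied constants in this section depend only on $n$, the separation $a$ and the integer $p$.

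\subsection{Approximate linear relations}
\label{SubsectionRelations}

\begin{proposition}
\label{PropRelations}
Let $k \in \{1, 2\}$ and $T, Z \geq 1$, and let $p$ be a positive integer such that
\begin{align}
\label{EqCondition}
(T Z^p)^k \leq Z^{2n + 2} \, .
\end{align}
Then for every $a$-separated set $L \subset B_Z$,
\[
\sum_{y_1, \dots, y_p \in L} \big( \sigma_T^{(k)} \big)^{\otimes p} \Big( \Big\{ \xi \in \C^p : \norm{\xi_1 y_1 + \dots + \xi_p y_p} \leq Z \Big\} \Big) \ll Z^{(2n + 2)p} \, .
\]
\end{proposition}

We call a point $\xi$ in the displayed set a \emph{solution} for the tuple $(y_1, \dots, y_p)$.

\begin{proof}[Proof of Proposition \ref{PropRelations} for the disc]
Let $h_j$ be the Euclidean distance from $y_j$ to the complex span of $y_1, \dots, y_{j - 1}$. If $h_j > 0$, then the component of $\sum_{\ell} \xi_{\ell} y_{\ell}$ along the $j$th Gram--Schmidt vector is $\xi_j h_j$ plus a linear function of $\xi_{j + 1}, \dots, \xi_p$. Given these later coordinates, the coordinate $\xi_j$ of a solution is thus confined to a disc of radius $Z/h_j$. By Fubini's Theorem, the set of solutions has measure at most
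\[
\prod_{j = 1}^p \pi \min(T, Z/h_j)^2 \, .
\]
Fix $y_1, \dots, y_{j - 1}$, whose complex span has real dimension at most $2j - 2$. We separate the cases $h_j > 1$ and $h_j \leq 1$ and use items (1) and (3) of Lemma \ref{LemmaPacking} to get
\[
\sum_{y_j \in L} \min(T, Z/h_j)^2 \ll Z^{2n} Z^2 + Z^{2j - 1} T^2 \ll Z^{2n + 2} \, ,
\]
where the last step is \eqref{EqCondition}. Summing over $y_p, y_{p - 1}, \dots, y_1$ in this order proves the claim.
\end{proof}

On the circle the relation is not linear in the parameters. We linearize it on short arcs, and select a well-conditioned subfamily of the vectors by the classical device of maximizing a volume.

\begin{proof}[Proof of Proposition \ref{PropRelations} for the circle]
Write $\xi_j = T \e^{i \phi_j}$ and divide $[0, 2\pi)^p$ into $O(Z^p)$ boxes with sides of length at most $1/Z$. Fix a box and a point $\phi^0$ in it, and put $v_j = \e^{i \phi_j^0} y_j$.

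Let $\phi, \phi'$ be two solutions in the box and let $b = \phi - \phi' \in \R^p$. Then
\[
\big| \e^{i\phi_j} - \e^{i\phi_j'} - i \e^{i\phi_j^0} b_j \big| \leq |b_j|/Z \, .
\]
Since $\norm{y_j} \leq \sqrt{2} \, Z$, subtracting the two relations gives
\begin{align}
\label{EqLinearized}
\Big\| \sum_{j = 1}^p b_j v_j \Big\| \leq \frac{2Z}{T} + \sqrt{2} \, p \max_j |b_j| \, .
\end{align}

For $I \subset \{1, \dots, p\}$ let $V_I = \spn_{\R} \{ v_j : j \in I \}$, and let $\mathrm{vol}(I)$ be the $|I|$-dimensional volume of the parallelepiped spanned by the $v_j$ with $j \in I$, where $\mathrm{vol}(\varnothing) = 1$. To each tuple we assign a set $I$ that maximizes $(3p)^{-|I|} \mathrm{vol}(I)$. Comparing $I$ with the sets obtained by removing or adding one index, we find that
\begin{align}
\label{EqIndependent}
\dist(v_j, V_{I \setminus \{j\}}) &\geq 3p \quad \mbox{ for } j \in I \, , \\
\label{EqDependent}
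\dist(v_j, V_I) &\leq 3p \quad \mbox{ for } j \notin I \, .
\end{align}

Suppose that the solutions $\phi, \phi'$ agree outside $I$. By \eqref{EqIndependent}, the left hand side of \eqref{EqLinearized} is at least $3p \max_j |b_j|$, so that $\max_j |b_j| \leq 2Z/T$. By Fubini's Theorem, the solutions in the box have $(\sigma_T^{(1)})^{\otimes p}$-measure
\[
\ll Z^{|I|} (T/Z)^{p - |I|} \, .
\]

Next we count the tuples to which a given set $I$ is assigned. There are $O(Z^{2n|I|})$ choices of $(y_j)_{j \in I}$. For $j \notin I$, Equation \eqref{EqDependent} places $y_j$ within distance $3p$ of the real subspace $\e^{-i\phi_j^0} V_I$, which has dimension at most $p - 1$. By item (3) of Lemma \ref{LemmaPacking} this leaves $O(Z^p)$ choices for $y_j$. Summing over the boxes and the sets $I$, the quantity to be estimated is
\[
\ll Z^p \sum_I \big( Z^{2n} \cdot Z \big)^{|I|} \big( Z^p \cdot T/Z \big)^{p - |I|} = \sum_I \big( Z^{2n + 2} \big)^{|I|} \big( T Z^p \big)^{p - |I|} \, .
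\]
This is $O(Z^{(2n + 2)p})$ by \eqref{EqCondition}.
\end{proof}

\subsection{A bilinear bound}
\label{SubsectionBilinear}

\begin{proposition}
\label{PropBilinear}
Let $k \in \{1, 2\}$, $T \geq Y \geq 1$ and $Z \geq 1$, and let $p$ be a positive even integer satisfying \eqref{EqCondition}. Let $P \subset B_Y$ and $L \subset B_Z$ be $a$-separated. Then for all $\beta : L \rightarrow \C$ and all measurable $q : \C \rightarrow \C$ of modulus at most $1$,
\[
\sum_{x \in P} \Big| \sum_{y \in L} \beta(y) \int q(\xi) \exp\Big( \frac{i \, \Re (\xi [y, x])}{YZ} \Big) d\sigma_T^{(k)}(\xi) \Big| \ll Y^{2n} Z^{2n + 2} \Big( \frac{T^{2n + 2}}{Y^{2n - 1}} \Big)^{1/p} \, .
\]
\end{proposition}

\begin{proof}
We take Fourier transforms on $\C^{1 + n} = \R^{2n + 2}$ with respect to the pairing $\Re [\cdot, \cdot]$, which differs from the Euclidean one by an isometry. Define
\[
F(v) = \sum_{y \in L} \beta(y) \int q(\xi) \, \e^{i \Re [\xi y / Z, v]} \, d\sigma_T^{(k)}(\xi) \, , \quad v \in \C^{1 + n} \, ,
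\]
so that the sum in the statement is $\sum_{x \in P} |F(x/Y)|$. Fix a real Schwartz function $\psi$ with $\psi(v) \geq 1$ for $\norm{v} \leq \sqrt{2}$, whose Fourier transform is supported in the ball of radius $1/p$. Put $H = F\psi$.

The Fourier transform of $\psi^p$ is bounded and supported in the unit ball. We expand $|F|^p = F^{p/2} \overline{F}^{p/2}$, integrate against $\psi^p$ and take absolute values. As $\sigma_T^{(k)}$ is invariant under $\xi \mapsto -\xi$, the result is at most a constant times the sum in Proposition \ref{PropRelations}. Hence
\begin{align}
\label{EqMoment}
\int |H(v)|^p \, dv \ll Z^{(2n + 2)p} \, .
\end{align}

The Fourier transform of $H$ is supported in the ball of radius $3T$. Thus $H$ is unchanged by convolution with $T^{2n + 2} \Psi(T \, \cdot)$, where $\Psi$ is a fixed Schwartz function whose Fourier transform is $1$ on the ball of radius $3$. By H\"older's inequality,
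\[
|H(v)|^p \ll T^{2n + 2} \int |H(v')|^p \, (1 + T\norm{v - v'})^{-2n - 3} \, dv' \, .
\]
Since $T \geq Y$, item (2) of Lemma \ref{LemmaPacking} shows that each ball of radius $1/T$ contains $O(Y)$ of the points $x/Y$ with $x \in P$. These points have norm at most $\sqrt{2}$. Summing over them and using \eqref{EqMoment}, we get
\[
\sum_{x \in P} |F(x/Y)|^p \leq \sum_{x \in P} |H(x/Y)|^p \ll Y \, T^{2n + 2} Z^{(2n + 2)p} \, .
\]
The proposition now follows from H\"older's inequality and the bound $|P| \ll Y^{2n}$.
\end{proof}

\section{The Fourier transform of the planar measure}
\label{SectionFourier}

We return to a lattice $\Gamma$ and assume that $n \geq 100$ and that $X$ is large. In Subsection \ref{SubsectionWeight} we construct a weight for which sums over $\Gamma$ become averages of bilinear sums, and in Subsection \ref{SubsectionProofFourier} we prove Theorem \ref{TheoremFourier}.

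\subsection{A factorizable weight}
\label{SubsectionWeight}

Fix a smooth function $\alpha : \R \rightarrow [0, 1]$ that is supported in $[1/200, 200]$ and equals $1$ on $[1/100, 100]$. Since $\PU(1, n)$ is transitive on pairs of points at a given distance, there is a non-negative function $W = W_X$ such that
\begin{align}
\label{EqWeight}
W\Big( \frac{c(x, y)}{X} \Big) = \int_{\HC} \alpha\Big( \frac{c(v, x)}{X^{1 - \kappa}} \Big) \, \alpha\Big( \frac{c(v, y)}{X^{\kappa}} \Big) \, dm(v) \, , \quad \forall \, x, y \in \HC \, .
\end{align}

\begin{lemma}
\label{LemmaWeight}
On the interval $[1/4, 8]$ we have $W \gg 1$ and $|W^{(j)}| \ll_j 1$ for all $j \geq 0$, uniformly for large $X$.
\end{lemma}

\begin{proof}
Let $X/4 \leq c(x, y) \leq 8X$, and let $v_0$ be the point of the geodesic segment from $x$ to $y$ with $c(v_0, y) = X^{\kappa}$. Since $\cosh(r + r')$ lies between $\cosh r \cosh r'$ and $2 \cosh r \cosh r'$ for $r, r' \geq 0$, we have $1/8 \leq c(v_0, x)/X^{1 - \kappa} \leq 8$. The integrand in \eqref{EqWeight} therefore equals $1$ on the unit ball around $v_0$, which gives $W \gg 1$.

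A point $v$ in the support of the integrand satisfies $d(x, v) + d(v, y) \leq d(x, y) + O(1)$ and $d(v, y) = d(v_0, y) + O(1)$. As geodesic triangles in $\HC$ are uniformly thin, this forces $d(v, v_0) = O(1)$. So the support has volume $O(1)$.

Now let $x = x(r)$ move at unit speed along a geodesic ray from $y$. For suitable representatives in $\cQ$, the function $g(r) = [x(r), v]$ is a linear combination of $\e^{r}$ and $\e^{-r}$. Thus $g'' = g$ and $2 \sinh(1) g'(r) = g(r + 1) - g(r - 1)$. The triangle inequality gives $|g(r \pm 1)| \leq \e |g(r)|$, so $g'/g$ is bounded. From $(g'/g)' = 1 - (g'/g)^2$ it follows that all derivatives of $\log c(v, x(r)) = \log |g(r)|$ are bounded. We may therefore differentiate \eqref{EqWeight} any number of times in $r$ with a bounded result. Finally, $r$ is a function of $\cosh(r)/X \in [1/4, 8]$ with bounded derivatives.
\end{proof}

Let $\nu_X^* = \sum_{\gamma \in \Gamma} W(c_{\gamma}/X) \, \tau_{c_{\gamma}/X}$. For a bounded continuous function $f$, unfolding \eqref{EqWeight} gives
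\begin{align}
\label{EqUnfolding}
\int f(|\zeta|) \, d\nu_X^*(\zeta) = \int_{\Gamma \backslash \HC} \sum_{\gamma_1, \gamma_2 \in \Gamma} \alpha\Big( \frac{c(v, \gamma_1 z)}{X^{1 - \kappa}} \Big) \alpha\Big( \frac{c(v, \gamma_2 w)}{X^{\kappa}} \Big) f\Big( \frac{c(\gamma_1 z, \gamma_2 w)}{X} \Big) dm(v) \, .
\end{align}
The orbits $\Gamma z$ and $\Gamma w$ are $a$-separated for some $a = a(\Gamma, z, w) > 0$, and the stabilizers of $z$ and $w$ are finite. After moving $v$ to $o$ by an element of $\PU(1, n)$, the double sum is a fixed multiple of a sum over $a$-separated sets
\[
P \subset B_Y \, , \quad L \subset B_Z \, , \quad \mbox{ where } \quad Y = 200 X^{1 - \kappa} \, , \quad Z = 200 X^{\kappa} \, .
\]
The bounds of Section \ref{SectionBilinear} are uniform in $P$ and $L$, hence in $v$, even when $v$ lies deep in a cusp. They can thus be integrated over $\Gamma \backslash \HC$, which has finite volume. In particular, taking $f = 1$ shows that $\nu_X^*$ has mass $O(X^{2n})$.

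\subsection{Proof of Theorem \ref{TheoremFourier}}
\label{SubsectionProofFourier}

Set $\varepsilon_1 = 9\kappa/2$ and $\varepsilon_2 = 21\kappa/2$. We first show that for $k \in \{1, 2\}$,
\begin{align}
\label{EqStarBound}
\int |\hat{\nu}_X^{\,*}| \, d\sigma_T^{(k)} \ll X^{2n + \varepsilon_k} (T/X)^k \, , \quad X^{1 - \kappa} \leq T \leq 2X^2 \, .
\end{align}
The function $\hat{\nu}_X^{\,*}$ is real and radial. If $q$ denotes its sign, then the left hand side of \eqref{EqStarBound} equals \eqref{EqUnfolding} with
\[
f(|\zeta|) = \int q(\xi) \, \e^{i \Re(\xi \zeta)} \, d\sigma_T^{(k)}(\xi) \, .
\]
We evaluate $f$ at $\zeta = [y, x]/X$ for $x \in P$ and $y \in L$. After rescaling $\xi$ by the constant $YZ/X = 200^2$, we have a sum as in Proposition \ref{PropBilinear}, with $T' = 200^2 \, T$ in place of $T$. Note that $Y \leq T' \leq Z^{2\sqrt{n}}$. Hence \eqref{EqCondition} holds if we let $p$ be the largest even integer with
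\[
p \leq \frac{2n + 2}{k} - 2\sqrt{n} \, .
\]
Since $T^2 Y \ll X^5$ and $1 \leq T/X^{1 - \kappa} \leq 2X^{1 + \kappa}$, Proposition \ref{PropBilinear} yields
\[
\int |\hat{\nu}_X^{\,*}| \, d\sigma_T^{(k)} \ll X^{2n + 2\kappa + \frac{5}{p}} \Big( \frac{T}{X^{1 - \kappa}} \Big)^{\frac{2n}{p}} \ll X^{2n + \varepsilon} \Big( \frac{T}{X} \Big)^k \, ,
\]
where
\[
\varepsilon = (2 + k)\kappa + \frac{(1 + \kappa)(2n - kp) + 5}{p} \, .
\]
Recall that $n \geq 100$, so that $\kappa \leq 0.1$ and $5 \leq 0.5 \sqrt{n}$. If $k = 1$, then $2n - p \leq 2\sqrt{n}$ and $p \geq 1.8 \, n$, whence
\[
\varepsilon \leq \Big( 3 + \frac{2.2 + 0.5}{1.8} \Big) \kappa = \varepsilon_1 \, .
\]
If $k = 2$, then $2n - 2p \leq 4\sqrt{n} + 2 \leq 4.2 \sqrt{n}$ and $p \geq 0.79 \, n$, whence
\[
\varepsilon \leq \Big( 4 + \frac{4.62 + 0.5}{0.79} \Big) \kappa < \varepsilon_2 \, .
\]
This proves \eqref{EqStarBound}.

It remains to pass from $W$ to $\chi$. We have $\nu_X = b \, \nu_X^*$ with $b(\zeta) = \chi(|\zeta|)/W(|\zeta|)$, extended by zero outside the support of $\chi$. By Lemma \ref{LemmaWeight}, $\hat{b}(\xi) \ll_A (1 + |\xi|)^{-A}$ for every $A$, uniformly in $X$. Let $X^{1 - 3/n} \leq T \leq X^2$, so that $T/2 \geq X^{1 - \kappa}$ for large $X$. In the convolution $\hat{\nu}_X = (2\pi)^{-2} \, \hat{b} * \hat{\nu}_X^{\,*}$, shifts of length more than $T/2$ contribute $O_A(X^{2n} T^{-A})$ at every point. Therefore
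\begin{align*}
|\hat{\nu}_X(T)| &\ll \sup_{T/2 \leq t \leq 2T} |\hat{\nu}_X^{\,*}(t)| + 1 \ll X^{2n - 1 + \varepsilon_1} \, , \\
\int |\hat{\nu}_X| \, d\sigma_T^{(2)} &\ll \int |\hat{\nu}_X^{\,*}| \, d\sigma_{2T}^{(2)} + 1 \ll T^2 X^{2n - 2 + \varepsilon_2} \, ,
\end{align*}
by \eqref{EqStarBound} with $k = 1$ and $k = 2$ respectively. These are items (1) and (2). \qed

\section{Complex hyperbolic analogues of the theorems of Sierpi\'nski and Cram\'er}
\label{SectionUpper}

With Theorem \ref{TheoremFourier} available, we can argue as in the Euclidean circle problem. Subsection \ref{SubsectionSmoothing} reduces the error term to a Bessel integral over high frequencies. We estimate this integral pointwise in Subsection \ref{SubsectionPointwise} and in mean square in Subsection \ref{SubsectionMeanSquare}.

\subsection{Smoothing in the plane}
\label{SubsectionSmoothing}

Fix a smooth radial probability density $\varphi$ supported in the unit disc of $\C$, and put $\varphi_{\delta} = \delta^{-2} \varphi(\cdot/\delta)$. Let $T_0 = X^{1 - 3/n}$ and
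\[
I_{\delta}(y) = \int_{T_0}^{X^2} \hat{\nu}_X(t) \, \hat{\varphi}(\delta t) \, J_1(yt) \, dt \, .
\]

\begin{lemma}
\label{LemmaSmoothing}
Let $X^{-3/2} \leq \delta \leq 1/4$ and $1 \leq y \leq 2$. Then
\[
E(yX) \ll |I_{\delta}(y - \delta)| + |I_{\delta}(y + \delta)| + \delta X^{2n} \, .
\]
\end{lemma}

\begin{proof}
Let $D_y \subset \C$ be the closed centred disc of radius $y$, and consider the signed measures
\[
\nu_X^0 = \int \chi(c/X) \, \tau_{c/X} \, dM(c) \quad \mbox{ and } \quad \eta = \nu_X - \nu_X^0 \, .
\]
The function $(1 - \chi) \mathbf{1}_{[0, y]}$ is smooth on $[0, \infty)$ and independent of $y \in [1, 2]$. Lemma \ref{LemmaSmoothCounting} with $T = 1$ thus gives
\[
E(yX) = \eta(D_y) + O(X^n \log X) \, .
\]
As $\nu_X$ is positive, $\nu_X(D_y)$ lies between the two numbers $(\nu_X * \varphi_{\delta})(D_{y \pm \delta})$. By Lemma \ref{LemmaMainTerm}, $(\nu_X^0 * \varphi_{\delta})(D_{y \pm \delta}) = \nu_X^0(D_y) + O(\delta X^{2n})$. Consequently
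\[
|\eta(D_y)| \leq \max_{\pm} |(\eta * \varphi_{\delta})(D_{y \pm \delta})| + O(\delta X^{2n}) \, .
\]

The Fourier transform of $\mathbf{1}_{D_{\rho}}$ is $2\pi \rho J_1(\rho t)/t$, so Parseval's formula gives
\[
(\eta * \varphi_{\delta})(D_{\rho}) = \rho \int_0^{\infty} \hat{\eta}(t) \, \hat{\varphi}(\delta t) \, J_1(\rho t) \, dt \, , \quad \rho = y \pm \delta \, .
\]
All derivatives of $J_0$ are bounded. For $t \leq T_0$ we may therefore apply Lemma \ref{LemmaSmoothCounting} to $f = \chi \, J_0(t \, \cdot)$ and obtain
\[
\hat{\eta}(t) \ll T_0^{n + \frac{1}{2}} X^n \log X \ll X^{2n - \frac{5}{2}} \, .
\]
Since $J_1(\rho t) \ll t^{-1/2}$, this range contributes $O(X^{2n - 2})$ to the integral. The range $t \geq X^2$ contributes $O(1)$, because $\hat{\eta} \ll X^{2n}$, the function $\hat{\varphi}$ decays rapidly and $\delta X^2 \geq X^{1/2}$. In the range $T_0 \leq t \leq X^2$, the contribution of $\nu_X^0$ is $O(1)$ by Lemma \ref{LemmaMainTerm}, and that of $\nu_X$ is $I_{\delta}(\rho)$.
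\end{proof}

We cover $[T_0, X^2]$ by the $O(\log X)$ intervals $[T/2, T]$, where $T$ runs through the set $\mathcal{T}$ of numbers $2^{-j} X^2 \geq T_0$ with $j \in \Z_{\geq 0}$.

\subsection{Proof of Theorem \ref{TheoremPointwise}}
\label{SubsectionPointwise}

Let $1/2 \leq \rho \leq 3$. We combine item (2) of Theorem \ref{TheoremFourier} with the bounds $J_1(\rho t) \ll t^{-1/2}$ and $\hat{\varphi}(\delta t) \ll (1 + \delta t)^{-1}$ to get
\[
I_{\delta}(\rho) \ll \sum_{T \in \mathcal{T}} \frac{T^{-3/2}}{1 + \delta T} \, T^2 X^{2n - 2 + 21\kappa/2} \ll \delta^{-1/2} X^{2n - 2 + 21\kappa/2} \, .
\]
For $\delta = X^{-4/3 + 7\kappa}$ the right hand side equals $\delta X^{2n}$. Lemma \ref{LemmaSmoothing} with $y = 1$ now gives $E(X) \ll X^{2n - 4/3 + 7\kappa}$. \qed

\subsection{Proof of Theorem \ref{TheoremMeanSquare}}
\label{SubsectionMeanSquare}

Take $\delta = X^{-3/2}$. The Hankel transform $f \mapsto \int_0^{\infty} f(t) J_1(\rho t) \, t \, dt$ is an isometry of $L^2((0, \infty), t \, dt)$, and $|\hat{\varphi}| \leq 1$. Hence
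\[
\int_0^{\infty} |I_{\delta}(\rho)|^2 \rho \, d\rho \leq \int_{T_0}^{X^2} |\hat{\nu}_X(t)|^2 \, \frac{dt}{t} \ll \sup_{T_0 \leq t \leq X^2} |\hat{\nu}_X(t)| \cdot \sum_{T \in \mathcal{T}} \frac{1}{T^2} \int_0^T |\hat{\nu}_X(t)| \, t \, dt \, .
\]
By the two items of Theorem \ref{TheoremFourier}, the right hand side is $O(X^{4n - 3 + 15\kappa} \log X)$. Squaring the bound of Lemma \ref{LemmaSmoothing} and integrating over $y$, we conclude that
\[
\frac{1}{X} \int_X^{2X} |E(x)|^2 \, dx = \int_1^2 |E(yX)|^2 \, dy \ll X^{4n - 3 + 15\kappa} \log X \ll X^{4n - 3 + 16\kappa} \, .
\]
This is the assertion of the theorem. \qed

\section{Picard modular groups}
\label{SectionPicard}

Let $n \geq 7$ and let $\Gamma$ be the Picard modular group. In Subsection \ref{SubsectionWeighted} we express a combination of its counting functions as a weighted count of Gaussian integers. We detect an oscillation of this count in Subsection \ref{SubsectionResonance} and prove Theorem \ref{TheoremPicard} in Subsection \ref{SubsectionProofPicard}.

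\subsection{A weighted circle problem}
\label{SubsectionWeighted}

By the theorems of Borel and Harish-Chandra \cite{BorelHarishChandra}, $\Gamma$ is a lattice and $\cQ \cap \Z[i]^{1 + n}$ is a finite union of orbits of $\mathrm{U}(1, n; \Z[i])$. Let $w_1, \dots, w_H$ represent these orbits. Their stabilizers are finite, so there are constants $b_1, \dots, b_H > 0$ such that
\begin{align}
\label{EqPicardCount}
\sum_{j = 1}^H b_j N(X; o, w_j) = \# \big\{ x \in \cQ \cap \Z[i]^{1 + n} : |x_0| \leq X \big\} = \sum_{\substack{\zeta \in \Z[i] \\ 1 \leq |\zeta| \leq X}} r_{2n}(|\zeta|^2 - 1) \, ,
\end{align}
where $r_{2n}(\ell)$ is the number of representations of $\ell$ as a sum of $2n$ squares. Lauret \cite{Lauret} uses this correspondence in the opposite direction, to count representations by Hermitian forms.

We need Hardy's asymptotic formula, see \cite[Chapter 12]{Grosswald}. For $\ell \geq 1$ it states that
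\begin{align}
\label{EqSingularSeries}
r_{2n}(\ell) = \frac{\pi^n \ell^{n - 1}}{(n - 1)!} \sum_{q = 1}^{\infty} A_q(\ell) + O(\ell^{n/2}) \, ,
\end{align}
where
\[
A_q(\ell) = \sum_{\substack{a \bmod q \\ (a, q) = 1}} \Big( \frac{1}{q} \sum_{x \bmod q} \e^{2\pi i a x^2/q} \Big)^{2n} \e^{-2\pi i a \ell/q} \, .
\]
Here $A_1 = 1$ and $A_2 = 0$. Quadratic Gauss sums have modulus at most $\sqrt{2q}$, so $|A_q(\ell)| \leq q (2/q)^n$ for all $q$.

\subsection{A resonant Bessel sum}
\label{SubsectionResonance}

Fix a non-zero smooth function $g \geq 0$ supported in $(1, 2)$, and define
\[
S(X) = \sum_{\zeta \in \Z[i] \setminus \{0\}} r_{2n}(|\zeta|^2 - 1) \, g(|\zeta|/X) \, J_0(2\pi |\zeta|) \, .
\]

\begin{proposition}
\label{PropResonance}
As $X \rightarrow +\infty$, the quotient $S(X)/X^{2n - 1}$ converges to a positive limit.
\end{proposition}

\begin{proof}
Put $h(\zeta) = |\zeta|^{2n - 2} g(|\zeta|)$. The sum has $O(X^2)$ non-zero terms, and in each of them $(|\zeta|^2 - 1)^{n - 1} = |\zeta|^{2n - 2} + O(X^{2n - 4})$. By \eqref{EqSingularSeries},
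\[
S(X) = \frac{\pi^n X^{2n - 2}}{(n - 1)!} \sum_{q = 1}^{\infty} \sum_{\zeta \in \Z[i]} A_q(|\zeta|^2 - 1) \, h(\zeta/X) \, J_0(2\pi |\zeta|) + O(X^{2n - 2}) \, .
\]
The function $\zeta \mapsto A_q(|\zeta|^2 - 1)$ is periodic modulo $q\Z[i]$. Its Fourier coefficients $a_q(\lambda)$, indexed by $\lambda \in q^{-1}\Z[i]$ modulo $\Z[i]$, satisfy $|a_q(\lambda)| \leq q (2/q)^n$. By Poisson summation, the sum over $\zeta$ equals $\sum_{\lambda \in q^{-1}\Z[i]} a_q(\lambda) K_X(\lambda)$, where
\[
K_X(\lambda) = \int_{\C} h(\zeta/X) J_0(2\pi |\zeta|) \, \e^{2\pi i \Re(\overline{\lambda} \zeta)} \, d\zeta = \frac{X^2}{2\pi} \int_0^{2\pi} \hat{h}\big( 2\pi X (\e^{i\phi} - \lambda) \big) \, d\phi \, .
\]
The rapid decay of $\hat{h}$ gives
\begin{align}
\label{EqKernelBound}
X^{-1} K_X(\lambda) \ll \big( 1 + X \big| |\lambda| - 1 \big| \big)^{-3} \, ,
\end{align}
so $X^{-1} K_X(\lambda) \rightarrow 0$ when $|\lambda| \neq 1$. When $|\lambda| = 1$, we use that $h$ is radial and that $J_0(t)^2 = (1 + \sin 2t)/(\pi t) + O(t^{-2})$ to see that
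\[
\frac{K_X(\lambda)}{X} = \frac{1}{X} \int_{\C} h(\zeta/X) J_0(2\pi |\zeta|)^2 \, d\zeta \longrightarrow C_h := \frac{1}{2\pi^2} \int_{\C} \frac{h(\zeta)}{|\zeta|} \, d\zeta > 0 \, .
\]
For $X \geq 1$, the right hand side of \eqref{EqKernelBound} is at most $(1 + ||\lambda| - 1|)^{-3}$, whose sum over $q^{-1}\Z[i]$ is $O(q^2)$. As $\sum_q q^3 (2/q)^n$ converges, dominated convergence yields
\[
\lim_{X \rightarrow +\infty} \frac{S(X)}{X^{2n - 1}} = \frac{\pi^n C_h}{(n - 1)!} \sum_{q = 1}^{\infty} \sum_{\substack{\lambda \in q^{-1}\Z[i] \\ |\lambda| = 1}} a_q(\lambda) \, .
\]
The term $q = 1$ equals $4$ and the term $q = 2$ vanishes. A centred circle of radius $q$ contains at most $4q$ Gaussian integers. The remaining terms therefore have total modulus at most
\[
4 \sum_{q = 3}^{\infty} q^2 (2/q)^n \leq 4 \cdot 128 \sum_{q = 3}^{\infty} q^{-5} < 3 \, ,
\]
and the limit is positive.
\end{proof}

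\subsection{Proof of Theorem \ref{TheoremPicard}}
\label{SubsectionProofPicard}

By \eqref{EqPicardCount},
\[
S(X) = \sum_{j = 1}^H b_j \int g(c/X) J_0(2\pi c) \, dN(c; o, w_j) \, .
\]
Lemma \ref{LemmaMainTerm} with $t = 2\pi X$ shows that replacing $N$ by $E$ changes the right hand side by $O(1)$. The function $c \mapsto g(c/X) J_0(2\pi c)$ is supported in $(X, 2X)$ and its derivative is $O(X^{-1/2})$. Integrating by parts and using Proposition \ref{PropResonance}, we find that for all large $X$,
\[
X^{2n - 1} \ll X^{-1/2} \sum_{j = 1}^H \int_X^{2X} |E(c; o, w_j)| \, dc \, .
\]
Thus, for each large $X$, the mean of $|E(\, \cdot \,; o, w_j)|$ over $[X, 2X]$ is $\gg X^{2n - 3/2}$ for at least one $j$. Some index $j$ occurs for an unbounded set of $X$, and we take $w = w_j$. \qed

\end{document}
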